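# The scattering matrix determines an asymptotically Euclidean manifold and its electromagnetic potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the scattering matrix at all energies determines a short-range asymptotically Euclidean manifold up to isometry, in every dimension $n\ge2$. The metric is not assumed known near infinity, and there is no hypothesis on topology, trapping or conjugate points. Obstacles, an electric potential and the gauge class of a magnetic potential are determined at the same time. In dimension two we allow an Aharonov–Bohm flux and impose a threshold condition that is automatic for nonnegative potentials. The main tool is a new unique continuation theorem from infinity for the wave equation, proved by a Morawetz estimate modulo polynomials in time.

## 1. Introduction

### 1.1. Results

Let $M$ be a connected smooth manifold of dimension $n\ge2$. We assume it is the union of a compact set and one end, identified with the exterior of a ball in $\mathbb R^n$. It may have a compact smooth boundary. Write $a\in\mathcal S^m$ if $\partial_x^\beta a=O(|x|^{m-|\beta|})$ for all $\beta$.

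Let $g$ be a smooth metric, $A$ a smooth real one-form and $V$ a smooth real function. Assume that for some $\epsilon\in(0,\frac12)$,
$$g-dx^2\in\mathcal S^{-1-\epsilon},\qquad A-\alpha\,d\theta\in\mathcal S^{-1-\epsilon},\qquad V\in\mathcal S^{-2-\epsilon}.\tag{1}$$
The Aharonov–Bohm term $\alpha\,d\theta$, with flux $\alpha\in\mathbb R$, is present only when $n=2$. Let
$$H=(d-iA)^*(d-iA)+V$$
with the Dirichlet boundary condition. For $k>0$ and $\phi\in L^2(\mathbb S^{n-1})$ there is a unique Dirichlet solution of $Hu=k^2u$ with
$$u\simeq|x|^{-(n-1)/2}\big(e^{-ik|x|}\phi+e^{ik|x|}S(k)\phi\big)$$
(Proposition 9). This defines the scattering matrix $S(k)$. It is the usual one up to the antipodal map and a constant factor; compare [EIO, Theorem 4.5].

When $n=2$ we use the following threshold condition.

**(Z)** Every Dirichlet solution of $Hu=0$ that tends to zero at infinity is zero.

It holds whenever $V\ge0$, since $|u|^2$ is then subharmonic.

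**Theorem 1.** *Let $(M_j,g_j,A_j,V_j)$, $j=1,2$, satisfy (1). If $n=2$, assume that both satisfy (Z) and that $\alpha_1,\alpha_2$ are not two different integers. Suppose $S_1(k)=S_2(k)$ for all $k>0$. Then $\alpha_1=\alpha_2$, and there are a diffeomorphism $\Phi:M_1\to M_2$ and a smooth $\kappa:M_1\to U(1)$ such that*
$$\Phi^*g_2=g_1,\qquad\Phi^*V_2=V_1,\qquad\Phi^*A_2=A_1-i\kappa^{-1}d\kappa ,$$
*with $\Phi(x)-x\to0$ and $\kappa\to1$ at infinity.*

**Corollary 2.** *(a) For every $n\ge2$, the scattering matrix of the Laplacian determines $(M,g)$ up to isometry among manifolds with $g-dx^2\in\mathcal S^{-1-\epsilon}$.*

*(b) Consider Aharonov–Bohm Hamiltonians with non-integer flux on exterior domains of the Euclidean plane, satisfying (1) and (Z). The scattering matrix determines the flux, the obstacles, $V$ and the gauge class of $A$.*

In (b), $\Phi$ is a Euclidean isometry asymptotic to the identity, so it is the identity.

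The key step is the next theorem. Here $r=|x|+o(1)$ is the geodesic radial coordinate of Section 2.

**Theorem 3.** *Assume (1). There is $R_0$ with the following property. Let $R\ge R_0$ and let $u$ be a smooth solution of $(\partial_t^2+H)u=0$ on $\mathbb R\times\{r>R\}$. If $u$ and all its derivatives are $O(r^{-N})$ for every $N$ in the region $r>|t|+R$, then $u=0$ in that region.*

No finite decay rate suffices, as the static multipoles of $\mathbb R^n$ show.

### 1.2. Earlier work

For compactly supported perturbations, uniqueness follows from the boundary control method [BK]. Isozaki and Lassas [IL, Theorem B] treat very general ends, but assume that the two ends are isometric to begin with. Joshi and Sá Barreto [JS] determine classical short-range metrics, for $n\ge3$, modulo rapidly decreasing terms.

Sá Barreto [SB1] solved the problem with an unknown end for asymptotically hyperbolic manifolds. With the asymptotically Euclidean problem in view, he asked in [SB2] for an analogue of Helgason's support theorem, and proved one for metrics that are warped products near infinity; see also [SB3]. Theorem 3 plays that role here. Alexakis, Schlue and Shao [ASS] prove unique continuation from infinity with time-dependent coefficients. In the zero-mass case they need vanishing on more than half of null infinity, which corresponds to $R<0$.

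For the Euclidean metric, Nicoleau [N] and Weder [We] treated one convex obstacle. Eskin, Isozaki and O'Dell [EIO], and then Eskin and Isozaki [EI], treated general obstacles. In the plane, [EIO] and [EI] assume that the short-range parts of the two sets of potentials differ by $O(|x|^{-\infty})$. They also assume either equal fluxes or a common convex obstacle. It is conjectured in [EIO] that the scattering matrix always determines a non-integer flux. Corollary 2(b) removes these assumptions and proves the conjecture under (1) and (Z).

Our hypotheses are more restrictive than those of earlier work in three respects. The papers [EIO, EI] allow $V\in\mathcal S^{-1-\epsilon}$. They do not need (Z). Finally, the question in [SB2] also concerns conic ends with non-round cross-section, which we do not treat.

### 1.3. Quoted results

Besides standard elliptic theory, facts about Bessel functions [Wa], and resolvent estimates for the model operators, we use two theorems. In both, $X$ is a compact connected Riemannian manifold with boundary, carrying smooth real time-independent $A$ and $V$, and $\Sigma\subset\partial X$ is open and nonempty.

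**(T)** ([T]; see [KOP, §2].) If a solution of $(\partial_t^2+H)u=0$ has zero Cauchy data on $(t_0-T,t_0+T)\times\Sigma$, then $u(t_0,x)=0$ whenever $d(x,\Sigma)<T$.

**(BC)** ([KOP, Theorem 1.1].) The Dirichlet-to-Neumann map of this wave equation on $(0,\infty)\times\Sigma$ determines $(X,g,A,V)$ up to an isometry and a unitary gauge transformation that are the identity on $\Sigma$.

Section 3 proves Theorem 3. Sections 4–6 use low energies to show that the two operators agree to infinite order at infinity. Section 7 uses Theorem 3 to show that they agree near infinity, and then applies (BC).

## 2. Normal form and notation

Put $\mathbb S=\mathbb S^{n-1}$ and $\mathfrak h=L^2(\mathbb S)$. The Christoffel symbols $\Gamma$ lie in $\mathcal S^{-2-\epsilon}$. For large $r$, the equation
$$y(r,\omega)=-\int_r^\infty(s-r)\,\Gamma_{s\omega+y}(\omega+\partial_sy,\omega+\partial_sy)\,ds$$
is solved by contraction in the norm $\sup r^\epsilon(|y|+r|\partial_ry|)$. Differentiating it gives $y\in\mathcal S^{-\epsilon}$. Thus $x=r\omega+y$ defines coordinates $(r,\omega)$ near infinity whose $r$-lines are geodesics.

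The quantities $g(\partial_r,\partial_r)$ and $g(\partial_r,\partial_\omega)$ are constant along these lines and tend to $1$ and $0$. Hence $g=dr^2+r^2h(r)$, with $h-h_0\in\mathcal S^{-1-\epsilon}$ and $h_0$ the round metric. The gauge function $-\int_r^\infty A(\partial_r)\,dr\in\mathcal S^{-\epsilon}$ removes the radial component of $A$.

Multiplying by $r^{(n-1)/2}(\det h/\det h_0)^{1/4}$, we identify $L^2$ of the end with $L^2(dr;\mathfrak h)$. Then
$$H=-\partial_r^2+r^{-2}\big(B(r)-\tfrac14\big),\qquad B(r)=\nu^2+P(r).\tag{2}$$
Here $\nu=(-\Delta_{\mathbb S}+(n-2)^2/4)^{1/2}$ if $n\ge3$, and $\nu=|-i\partial_\theta-\alpha|$ if $n=2$. The operator $P(r)$ is a symmetric differential operator on $\mathbb S$ of order at most two. *Its coefficients lie in $\mathcal S^{-\epsilon}$, and its second-order coefficients lie in $\mathcal S^{-1-\epsilon}$.* These changes tend to the identity at infinity and do not alter $S(k)$. We use this representation on the end from now on.

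Let $\phi_a$ be an orthonormal eigenbasis of $\nu$, with eigenvalues $\mu_a$. For $n=2$ we take the normalized $e^{il\theta}$, with $\mu_l=|l-\alpha|$. In all cases the spectrum of $\nu$ lies in at most two cosets of $\mathbb Z$.

Extend $r$ to a smooth function $r\ge1$ on $M$. The letter $\chi$ denotes a smooth function of $r$, supported in the end and equal to $1$ near infinity. For $T=1,2,4,\dots$ put
$$|u|_T=T^{-1/2}\|u\|_{L^2(T\le r<2T)}.$$
The Agmon–Hörmander spaces $\mathcal B$ and $\mathcal B^*$ have norms $\sum_TT|f|_T$ and $\sup_T|u|_T$. We write $u\simeq0$ if $|u|_T\to0$.

For $0<\ell\le\min(T,1/k)$, rescaled elliptic estimates give
$$\sum_{j\le2}\ell^j|\nabla^ju|_T\le C\sum_{T/2\le T'\le2T}\big(|u|_{T'}+\ell^2|(H-k^2)u|_{T'}\big).\tag{3}$$
An angular derivative costs a factor $r$. Therefore
$$|r^{-2}Pu|_T\le CT^{-1-\epsilon}\sum_{j\le2}|\nabla^ju|_T.\tag{4}$$

## 3. Unique continuation from infinity

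The idea is to integrate the solution $N$ times in $t$. A cutoff error lying within distance $b$ of the light cone then has size $b^N/N!$. The constants of integration are polynomials in $t$, so we need an estimate modulo polynomials that is uniform in their degree.

### 3.1. The estimate

In this section put
$$\rho=r+1,\qquad s=\log\rho,\qquad\tau=t/\rho\in[-1,1].$$
Norms of functions of $(s,\tau,\omega)$ are taken in $L^2(ds\,d\tau\,d\omega)$. A *test function* is a smooth function on $|\tau|\le1$, supported in $r\ge R_0$, which decays with all its derivatives faster than every power of $r$. There is no boundary condition at $\tau=\pm1$.

Let $\mathcal D=\tau\partial_\tau+\frac12$ and $\mathcal L=-\partial_\tau(1-\tau^2)\partial_\tau+\frac14$. From (2),
$$\mathcal P:=\rho^2(\partial_t^2+H)=\mathcal P_0+\tilde P,\qquad\mathcal P_0=-\partial_s^2+2\mathcal D\partial_s-\mathcal L+\nu^2,$$
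where $\tilde P=(\rho^2/r^2-1)(\nu^2-\frac14)+(\rho/r)^2P$. For large $r$ and $\phi\in C^\infty(\mathbb S)$,
$$\|\langle\nu\rangle^{-1}\tilde P\phi\|\le C\rho^{-1}\|\langle\nu\rangle\phi\|+C\rho^{-\epsilon}\|\phi\|,\tag{5}$$
$$-\langle(\partial_s\tilde P)\phi,\phi\rangle\ge\rho^{-1}\|\langle\nu\rangle\phi\|^2-C\rho^{1-2\epsilon}\|\phi\|^2.\tag{6}$$
For (6), note that $-\partial_s(\rho^2/r^2)\ge2/\rho$. The terms coming from $P$ are bounded by $C\rho^{-1-\epsilon}\|\langle\nu\rangle\phi\|^2+C\rho^{-\epsilon}\|\langle\nu\rangle\phi\|\|\phi\|$.

Let $\Pi_N$ be the orthogonal projection of $L^2(-1,1)$ onto the complement of the polynomials of degree less than $N$. Both $\mathcal P$ and $\mathcal P_0$ preserve such polynomials in $\tau$. Hence $\Pi_N\mathcal P=\Pi_N\mathcal P\Pi_N$.

Fix $\beta\in(\frac12-\epsilon,\frac12)$ so that all the numbers $\beta+\frac12\pm\mu_a$ stay a positive distance from $\mathbb Z$.

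**Lemma 4.** *For test functions with $v=\Pi_Nv$,*
$$\|\rho^\beta v\|\le C\|\rho^\beta\langle\nu\rangle^{-1}\Pi_N\mathcal P_0v\|,$$
*where $C$ is independent of $N$ and $R_0$.*

*Proof.* Expand in the $\phi_a$ and take the Fourier transform of $\rho^\beta v$ in $s$. This replaces $\nu$ by a number $\mu$ and $\partial_s$ by $z=-\beta+i\xi$.

Let $p_j$ be the orthonormal Legendre polynomials and $\lambda_j=j+\frac12$. Then $\mathcal Lp_j=\lambda_j^2p_j$ and $p_j(\pm1)=(\pm1)^j\lambda_j^{1/2}$. The operator $\mathcal D$ does not raise degrees, and
$$\langle\mathcal Df,h\rangle+\langle f,\mathcal Dh\rangle=(f\bar h)(1)+(f\bar h)(-1).\tag{7}$$
So $\langle\mathcal Dp_l,p_j\rangle$ equals $\lambda_j$ if $l=j$, equals $2(\lambda_j\lambda_l)^{1/2}$ if $l-j$ is positive and even, and is zero otherwise.

Treat each parity separately, so that all indices below have the same parity and are at least $N$. Let $v_j,F_j$ be the Legendre coefficients of $v$ and $\mathcal P_0v$. Put
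$$y_j=\sum_{l\ge j}\lambda_l^{1/2}v_l,\qquad d_j^\pm=\mu^2-(\lambda_j\pm z)^2.$$
The equation reads
$$d_j^-v_j+4z\lambda_j^{1/2}y_{j+2}=F_j,\qquad\text{equivalently}\qquad d_j^-y_j=d_j^+y_{j+2}+\lambda_j^{1/2}F_j.\tag{8}$$

Write $[X]=(1+X^2+\xi^2)^{1/2}$ and $D_j=[\lambda_j-\mu][\lambda_j+\mu]$. For $X=\lambda_j\pm\mu$, the choice of $\beta$ gives $|X-z|\asymp[X]$. Thus $|d_j^-|\asymp D_j$, and
$$\log\frac{|X+z|}{|X-z|}\le\frac{-2\beta X}{|X-z|^2}=\beta\log\frac{[X]}{[X+2]}+O([X]^{-2}).$$
The errors are uniformly summable in $j$, so
$$\prod_{j\le m<l}|d_m^+/d_m^-|\le C(D_j/D_l)^\beta.$$

Since $v$ is smooth in $\tau$, $y_j$ decreases rapidly. Solving (8) from $j=\infty$ gives
$$|v_j|\le\frac{C|F_j|}{D_j}+C\langle\xi\rangle\,\lambda_j^{1/2}D_j^{\beta-1}\sum_l\lambda_l^{1/2}D_l^{-\beta-1}|F_l|.$$
For $\beta'=\pm\beta$ we have $2\beta'<1$, and hence
$$\sum_j\lambda_jD_j^{2\beta'-2}\le[\mu]^{2\beta'-1}\sum_j[\lambda_j-\mu]^{2\beta'-2}\le C\big([\mu]\langle\xi\rangle\big)^{2\beta'-1}.$$
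Cauchy–Schwarz and $D_j\ge[\mu]$ now give $\|(v_j)\|_{\ell^2}\le C[\mu]^{-1}\|(F_j)\|_{\ell^2}$. Plancherel's theorem finishes the proof. ∎

**Proposition 5.** *If $R_0$ is large, then for every $N$ and every test function $\tilde v$,*
$$\|\rho^\beta\Pi_N\tilde v\|\le C\big(\|\rho^\beta F\|+\|\partial_sF\|\big),\qquad F=\Pi_N\mathcal P\tilde v.$$
*Neither $R_0$ nor $C$ depends on $N$.*

*Proof.* Let $v=\Pi_N\tilde v$. We use Morawetz's dilation multiplier $\partial_s=t\partial_t+\rho\partial_\rho$, which commutes with $\Pi_N$:
$$\operatorname{Re}\langle F,\partial_sv\rangle=\operatorname{Re}\langle\mathcal Pv,\partial_sv\rangle=2\operatorname{Re}\langle\mathcal D\partial_sv,\partial_sv\rangle-\tfrac12\langle(\partial_s\tilde P)v,v\rangle.$$
The first term on the right is nonnegative by (7). Integrate by parts on the left and use (6) to get
$$\|\rho^{-1/2}\langle\nu\rangle v\|\le C(\|\partial_sF\|+\|\rho^\beta v\|).$$
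Lemma 4 and (5) give
$$\|\rho^\beta v\|\le C\|\rho^\beta F\|+CR_0^{\beta-1/2}\|\rho^{-1/2}\langle\nu\rangle v\|+CR_0^{-\epsilon}\|\rho^\beta v\|.$$
Combine these two estimates and take $R_0$ large. ∎

### 3.2. Proof of Theorem 3

Fix $\eta>0$ and put $b=R+1+\eta$. Let $\zeta_0$ be smooth, zero near $(-\infty,0]$, and one on $[\eta,\infty)$. Set
$$w=\zeta_0(r-t-R)\,\zeta_0(r+t-R)\,u,\qquad f=(\partial_t^2+H)w.$$
Both are test functions, and $f$ is supported in $\rho-|t|\le b$.

Let $I$ denote integration in time from $t=0$, and put $v_N=I^Nw$ for $N\ge1$. The coefficients do not depend on $t$, so $(\partial_t^2+H)v_N-I^Nf$ is a polynomial in $t$ of degree less than $N$. Thus $\Pi_N\mathcal Pv_N=\Pi_N\rho^2I^Nf$.

On $|t|\le\rho$, the support of $f$ gives $|I^Nf|\le(b^N/N!)\sup_t|f|$. Also $\partial_sI^Nf=I^N(\partial_s+N)f$. Proposition 5 yields
$$\|\Pi_Nv_N\|\le CN\,b^N/N!.\tag{9}$$

*Vanishing in a smaller region.* Pair $v_N$ with the $N$th Legendre polynomial. Rodrigues' formula and $\partial_\tau^Nv_N=\rho^Nw$ turn (9) into
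$$\Big\|\Big(\frac\rho{2b}\Big)^N\int_{-1}^1(1-\tau^2)^Nw\,d\tau\Big\|_{L^2(ds\,d\omega)}\le CN.$$
The functions $(N/\pi)^{1/2}(1-\tau^2)^N$ form an approximate identity. So $u|_{t=0}=0$ for $\rho>2b$. The same argument applies to $\partial_tu$. By finite propagation speed, $u=0$ for $\rho-|t|>2b$.

*The sharp region.* Fix $\lambda\in(1,2)$, and work in $\rho>\rho_1$ with $\rho_1$ large. There $v_N=0$ on $J=\{|\tau|\le1-2b/\rho_1\}$. So the polynomial $(1-\Pi_N)v_N$ equals $-\Pi_Nv_N$ on $J$.

If $\rho_1$ is large enough, every polynomial $p$ of degree less than $N$ satisfies
$$\|p\|_{L^2(-1,1)}\le CN\lambda^N\|p\|_{L^2(J)}.$$
This follows by expanding in the Legendre polynomials of $J$ and using the classical bound $|P_j(x)|\le(|x|+\sqrt{x^2-1})^j$ for $|x|\ge1$. Hence
$$\|v_N\|_{L^2(\rho>\rho_1)}\le CN^2(\lambda b)^N/N!.$$

For $\psi\in C_c^\infty(\{\rho>\rho_1\})$ define
$$G(\sigma)=\int w(\rho-\sigma,r,\omega)\psi(r,\omega)\,dr\,d\omega,\qquad0\le\sigma\le2b,$$
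where the first argument of $w$ is $t$. We have $N!\int_0^\rho v_N\,dt=\int_0^{2b}\sigma^Nw(\rho-\sigma)\,d\sigma$. So the $N$th moment of $G$ is $O(N^2(\lambda b)^N)$. By the Paley–Wiener theorem, $G=0$ for $\sigma>\lambda b$. Negative times are treated in the same way.

Thus $u=0$ where $\rho>\rho_1$ and $\rho-|t|>\lambda b$. Applying (T) from a large sphere, along radial geodesics, removes the restriction $\rho>\rho_1$. Now let $\lambda\downarrow1$ and $\eta\downarrow0$. ∎

## 4. A stationary estimate uniform in the energy

Fix $0<\delta<\epsilon/2$. The next estimate uses multipliers of the kind introduced by Kato [K] and Froese–Herbst [FH].

**Lemma 6.** *For each $\gamma>0$ there are $R,C$ with the following property. Let $k>0$, $\Lambda\ge\max(R,1/k)$ and $\ell=\min(T,\Lambda)$. If $w\in H^2_{\rm loc}$ is supported in $r\ge R$ and $w\simeq0$, then*
$$\sup_T\ell^{\gamma-\delta-1/2}|w|_T\le C\sum_T\ell^{\gamma+1/2}\,T\,|(H-k^2)w|_T.\tag{10}$$

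*Proof.* Assume the right side is finite. By (3) and $w\simeq0$, cutting $w$ off at a large radius produces an error that tends to zero in $\mathcal B$. So we may assume $w$ has compact support.

Now let $s=\log r$, and let primes denote $\partial_s$. For a weight $\varphi(s)$ put $v=e^\varphi r^{-1/2}w$ and $Z=\varphi''-\varphi'^2$. Then
$$f:=e^\varphi r^{3/2}(H-k^2)w=-v''+2\varphi'v'+(B-k^2r^2+Z)v.$$
For real functions $b(s),c(s)$, integration by parts gives
$$\begin{aligned}\operatorname{Re}\int\langle f,bv'+cv\rangle\,ds=\int\Big\{&(2\varphi'b+\tfrac12b'+c)\|v'\|^2+\big\langle\big((c-\tfrac12b')B-\tfrac12bB'\big)v,v\big\rangle\\&+\big((b+\tfrac12b'-c)k^2r^2+Y\big)\|v\|^2\Big\}\,ds,\end{aligned}\tag{11}$$
where $Y=cZ-\frac12(bZ)'-(\varphi'c)'-\frac12c''$.

We choose $\eta$ small, then $R$ and $K$ large. Put $r_1=eK\Lambda$ and take any $T\ge r_1$. Let $a(r)=r$ for $r\le r_1$, and for $r\ge r_1$ let
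$$\dot a=\frac{da}{dr}=\max\big\{(r_1/r)^2,\ \min(r_1/T,\ r_1T/r^2)\big\}.$$
Then $a$ is concave and $a\le4r_1$. Let $\zeta(s)$ be a translate of a fixed smooth cutoff, equal to $1$ for $r\le K\Lambda$ and to $0$ for $r\ge r_1$. Set
$$\varphi'=\zeta(\gamma-r^{-2\delta}),\qquad b=a/r,\qquad c=\zeta\eta r^{-2\delta}+(1-\zeta)b/2.$$
Normalize $\varphi$ so that $e^\varphi\asymp\min(r,\Lambda)^\gamma$.

We have $\eta r^{-2\delta}b\le c-\frac12b'\le1$. As forms, $B\ge\frac12\nu^2-Cr^{-\epsilon}$ and $\pm B'\le Cr^{-\epsilon}\langle\nu\rangle^2$. So the operator term in (11) is at least $-Cr^{-\epsilon}\|v\|^2$. Also $Y$ is bounded independently of $K,\Lambda,T$. There are three regions.

* For $r\le K\Lambda$, we have $b=1$ and $Y=(2\delta\gamma+2\delta^2+O(\eta)+o(1))r^{-2\delta}$. This absorbs $Cr^{-\epsilon}$.
* For $K\Lambda\le r\le r_1$, the coefficient of $\|v'\|^2$ is bounded below by a positive constant. The term $(1-c)k^2r^2\ge K^2/2$ absorbs all bounded errors.
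* For $r\ge r_1$, the coefficients of $\|v'\|^2$ and $k^2r^2\|v\|^2$ both equal $\dot a/2$. The bound $\dot ak^2r^2\ge K^2$ again absorbs the errors.

Put $b_0=\min(1,\Lambda/r)\asymp b$ and $m_0=r^{-\delta}+r/\Lambda$. The integrand on the right of (11) is nonnegative. It dominates a constant multiple of $b_0(\|v'\|^2+m_0^2\|v\|^2)$ for $r\le r_1$ and for $T\le r\le eT$.

Let $X^2$ be the supremum, over unit $s$-intervals, of the integral of this last expression. Since $T$ is arbitrary and $c\le Cb_0m_0$, (11) gives
$$X^2\le CX\sum_{j\in\mathbb Z}\|b_0^{1/2}f\|_{L^2(j<s<j+1)}.$$
Dividing by $X$ and returning to $w$ gives (10). ∎

**Corollary 7** (Rellich's theorem). *If $k>0$, $w\simeq0$ and $(H-k^2)w=0$ near infinity, then $w=0$ near infinity.*

*Proof.* Letting $\Lambda\to\infty$ in (10), applied to a cutoff of $w$, shows that $w$ decreases rapidly. Apply Theorem 3 to $e^{ikt}w$. ∎

**Lemma 8.** *The spectral subspace $\mathcal N$ of $H$ for $(-\infty,0]$ is finite-dimensional. For large $\gamma$, no nonzero Dirichlet solution of $Hu=0$ has $|u|_T=O(T^{-\gamma})$.*

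*Proof.* For $w=r^{1/2}v$ supported far out, Hardy's inequality in $s$ gives
$$\langle Hw,w\rangle=\int\big(\|v'\|^2+\langle Bv,v\rangle\big)ds\ge c\int\big(\|v'\|^2+\|\nu v\|^2+s^{-2}\|v\|^2\big)ds.$$
A quadratic partition of unity then gives a compact set $\mathcal K$ such that restriction to $\mathcal K$ is injective on $\mathcal N$, and $\|u\|_{H^1(\mathcal K)}\le C\|u\|_{L^2(\mathcal K)}$ on $\mathcal N$. Hence $\dim\mathcal N<\infty$.

The spaces of zero-energy solutions with $|u|_T=O(T^{-\gamma})$ therefore stabilize as $\gamma\to\infty$. Their intersection is zero, by Theorem 3 and elliptic unique continuation. ∎

## 5. Scattering solutions

The following proposition is standard. We recall the argument to cover our combination of hypotheses.

**Proposition 9.** *(a) For $k>0$ and $\phi\in\mathfrak h$ there is a unique Dirichlet solution $E(k)\phi\in\mathcal B^*$ of $Hu=k^2u$ of the form*
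$$E(k)\phi\simeq e^{-ikr}\phi+e^{ikr}S(k)\phi.$$
*Every Dirichlet solution in $\mathcal B^*$ arises in this way, and $S(k)$ is isometric.*

*(b) The formula $\mathcal Ff(k)=(2\pi)^{-1/2}E(k)^*f$ defines a partial isometry of $L^2(M)$ onto $L^2(\mathbb R_+;\mathfrak h)$, with kernel $\mathcal N$ and $\mathcal FH=k^2\mathcal F$.*

*Proof.* Let $H_0$ be the Euclidean Laplacian if $n\ge3$, and the pure Aharonov–Bohm operator outside a disc if $n=2$. Its resolvent is bounded $\mathcal B\to\mathcal B^*$ up to the positive real axis. The boundary values satisfy the radiation conditions $(\partial_r\mp ik)u\simeq0$. See [AH] and [EIO, §2].

For $u=(H-z)^{-1}f$,
$$\chi u=(H_0-z)^{-1}\big(\chi f+[H,\chi]u-r^{-2}P\chi u\big).$$
By (4), $\|u\|_{\mathcal B^*}\le C(\|f\|_{\mathcal B}+\|u\|_{L^2(\mathcal K)})$ for a compact $\mathcal K$, and limits as $z\to k^2\pm i0$ satisfy the radiation condition. A homogeneous Dirichlet solution has zero current $\operatorname{Im}\langle\partial_ru,u\rangle_{\mathfrak h}$. If it satisfies a radiation condition it is therefore $\simeq0$, and so vanishes by Corollary 7. The usual compactness argument now gives $R_\pm=(H-k^2\mp i0)^{-1}:\mathcal B\to\mathcal B^*$.

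Let $u\in\mathcal B^*$ and $(H-k^2)u=f\in\mathcal B$. Each mode satisfies $(\partial_r^2+k^2)\langle u,\phi_a\rangle\in L^1$, so it is asymptotic to $c_a^-e^{-ikr}+c_a^+e^{ikr}$. The vectors $c^\pm(u)=\sum c_a^\pm\phi_a$ lie in $\mathfrak h$. If $\Pi$ projects onto the modes $\mu_a>\mu$, then
$$\partial_r\operatorname{Im}\langle\partial_ru,\Pi u\rangle_{\mathfrak h}=\operatorname{Im}\langle r^{-2}Pu-f,\Pi u\rangle_{\mathfrak h}.$$
By (4) and dominated convergence, the current of $\Pi u$ at infinity tends to zero as $\mu\to\infty$. Under a radiation condition this current is $\pm k\lim_T|\Pi u|_T^2$. Hence $R_\pm f\simeq e^{\pm ikr}\psi_\pm$ for some $\psi_\pm\in\mathfrak h$.

For smooth $\phi$ put $E(k)\phi=(1-R_+(H-k^2))\chi e^{-ikr}\phi$. For every Dirichlet solution $y\in\mathcal B^*$, Green's formula gives
$$\langle f,y\rangle=2ik\langle\psi_-,c^-(y)\rangle.$$
So $\|y\|_{\mathcal B^*}\le C\|c^-(y)\|$. Together with density and conservation of current, this proves (a).

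It also gives $E(k)^*f=2ik\psi_-$. Since $\operatorname{Im}\langle R_+f,f\rangle=k\|\psi_-\|^2$, Stone's formula gives (b), with surjectivity following from the injectivity of $E(k)$. ∎

We next construct solutions that are close to Bessel functions at low energy. If $n=2$, shrink $\delta$ so that $2\delta$ is smaller than every positive $\mu_a$.

Call $\sigma>2\delta$ *admissible* if no nonzero Dirichlet solution of $Hu=0$ has $|u|_T=O(T^{1/2+2\delta-\sigma})$. All large $\sigma$ are admissible by Lemma 8. If $n=2$, such a solution is pointwise $O(r^{2\delta-\sigma})$ as a function on $M$. So under (Z) every $\sigma>2\delta$ is admissible.

Put $j_a=\sqrt{kr}\,J_{\mu_a}(kr)\phi_a$ and $\ell=\min(T,1/k)$. For $\mu_a\ge\sigma$, the standard Bessel bounds [Wa, §§3.31, 13.74] give
$$|j_a|_T\le C\langle\mu_a\rangle(k\ell)^{\sigma+1/2}.$$
For small $k$, the same bound holds for $\partial_rj_a$ on any fixed compact set.

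**Lemma 10.** *Let $\sigma$ be admissible. There are $k_0,C$ such that, for $0<k<k_0$ and every $a$ with $\mu_a\ge\sigma$, there is a Dirichlet solution $u_a=\chi j_a+e_a$ of $Hu_a=k^2u_a$ with*
$$\sum_{j\le2}\ell^j|\nabla^je_a|_T\le C\langle\mu_a\rangle^3\,\ell^{-\delta}(k\ell)^{\sigma+1/2}.\tag{12}$$

*Proof.* Take $\gamma=\sigma-\delta$ and $\Lambda=1/k$. We claim that for small $k$, (10) holds for all compactly supported smooth $w$ on $M$ with $w|_{\partial M}=0$.

A cutoff gives (10) with an extra term $C\|w\|_{L^2(\mathcal K)}$, where $\mathcal K$ is compact. If the claim failed, there would be $k_j\to0$ and $w_j$ with $\|w_j\|_{L^2(\mathcal K)}=1$ for which the right side of (10) tends to zero. A subsequence would converge locally to a nonzero Dirichlet solution of $Hw=0$ with $|w|_T=O(T^{1/2+2\delta-\sigma})$. This contradicts admissibility.

Now $G=-(H-k^2)\chi j_a$ satisfies $|G|_T\le C\langle\mu_a\rangle^3T^{-2-\epsilon}(k\ell)^{\sigma+1/2}$. Since $\sum_TT^{-1-\epsilon}\ell^{1+2\delta}\le C$, the claim gives
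$$|\langle w,G\rangle|\le C\langle\mu_a\rangle^3k^{\sigma+1/2}\sum_T\ell^{\gamma+1/2}T|(H-k^2)w|_T.$$
By Hahn–Banach there is $e_a$ with $\langle(H-k^2)w,e_a\rangle=\langle w,G\rangle$ for all such $w$, and $|e_a|_T\le C\langle\mu_a\rangle^3k^{\sigma+1/2}\ell^{\gamma+1/2}$. By elliptic regularity it is a smooth Dirichlet solution of $(H-k^2)e_a=G$. Estimate (3) gives the bounds on its derivatives. ∎

**Equality of the fluxes.** Let $n=2$ and $l\ne\alpha$. Lemma 10 applies with $\sigma=\mu_l$ and gives $|e_l|_T=O(k^\delta)$ for $T\ge1/k$. The asymptotics of $J_\mu$ and Proposition 9(a) then give
$$S(k)e^{il\theta}\longrightarrow-ie^{-i\pi|l-\alpha|}e^{il\theta}\qquad(k\to0).$$
Under the hypotheses of Theorem 1, it follows that $|l-\alpha_1|\equiv|l-\alpha_2|\pmod2$ for all integers $l\ne\alpha_1,\alpha_2$.

Large $l$ gives $\alpha_1-\alpha_2\in2\mathbb Z$. If $\alpha_1\ne\alpha_2$, an integer $l$ strictly between them gives $\alpha_1+\alpha_2\in2\mathbb Z$. Then both are integers, which is excluded. Hence $\alpha_1=\alpha_2$.

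## 6. Agreement to infinite order

From now on assume the hypotheses of Theorem 1. Identify the two ends by their coordinates $(r,\omega)$. Both operators have the form (2) with the same $\nu$.

**Proposition 11.** *The coefficients of $q=\chi(B_2-B_1)$ lie in $\mathcal S^{-m}$ for every $m$.*

*Proof.* They lie in $\mathcal S^{-\epsilon}$. Assume they lie in $\mathcal S^{-m}$ for some $m>0$. We show that they lie in $\mathcal S^{-m-\delta/2}$.

**Step 1: an integral identity.** Let $u^1,u^2\in\mathcal B^*$ be any Dirichlet solutions for $H_1,H_2$ at energy $k^2$. Write $u^1=E_1(k)\phi$. Since $S_1=S_2$, the function $w=\chi u^1-E_2(k)\phi$ on $M_2$ satisfies $w\simeq0$. By (4), $(H_2-k^2)w\in\mathcal B$. Green's formula with a large cutoff gives $\langle(H_2-k^2)w,u^2\rangle=0$, that is,
$$\langle r^{-2}qu^1,u^2\rangle=\langle[\partial_r^2,\chi]u^1,u^2\rangle.\tag{13}$$

Insert the solutions $u^1_a,u^2_b$ of Lemma 10, constructed with a cutoff equal to $1$ on $\operatorname{supp}\chi$. Use admissible exponents with $\sigma+\sigma'\ge m+1$, and let $m'=\max(m,1+\epsilon)$.

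Up to fixed powers of $\langle\mu_a\rangle\langle\mu_b\rangle$, the right side of (13) is $O(k^{\sigma+\sigma'+1})$. The terms on the left that contain $e_a$ or $e_b$ are bounded by
$$C\sum_TT^{-1}\Big(T^{-m}\frac T\ell+T^{-m'}\frac{T^2}{\ell^2}\Big)\ell^{-\delta}(k\ell)^{\sigma+\sigma'+1}\le Ck^{1+m+\delta}.$$
Therefore
$$I_{ab}(k):=\int_0^\infty\langle q(r)\phi_a,\phi_b\rangle J_{\mu_a}(kr)J_{\mu_b}(kr)\frac{dr}r$$
satisfies
$$|I_{ab}(k)|\le C(\langle\mu_a\rangle\langle\mu_b\rangle)^C\min(1,k^{m+\delta}).\tag{14}$$
For $k\ge k_0$ this follows from $|J_\mu|\le1$.

Fix a large $\sigma_0\ge m+1$ that is admissible for both operators, and call a mode *high* if $\mu_a\ge\sigma_0$. Then (14) holds uniformly for pairs of high modes. If $n=2$, it also holds for each pair with $\mu_a,\mu_b>0$ and $\mu_a+\mu_b\ge m+1$, by taking $\sigma=\mu_a$ and $\sigma'=\mu_b$. Call all these pairs *usable*.

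**Step 2: Mellin transform.** The operator $\hat q(z)=\int q(r)r^{z-1}dr$ is holomorphic for $\operatorname{Re}z<m$. Its coefficients decrease rapidly in $C^\infty$ along vertical lines. By (14), $\hat I_{ab}(z)=\int_0^\infty I_{ab}(k)k^{-z-1}dk$ is holomorphic for $0<\operatorname{Re}z<m+\delta$.

Put $d_{ab}=|\mu_a-\mu_b|$ and $G(x,z)=\Gamma(1+\frac{x+z}2)/\Gamma(\frac{x-z}2)$. For $0<\operatorname{Re}z<m$, Fubini's theorem, the Weber–Schafheitlin integral [Wa, §13.41] and the reflection formula give
$$\langle\hat q(z)\phi_a,\phi_b\rangle=\hat I_{ab}(z)\,\frac{2^{1+z}\pi\,G(\mu_a+\mu_b,z)\,G(d_{ab},z)}{\Gamma(1+z)\,\sin\frac\pi2(d_{ab}-z)}.\tag{15}$$
The fraction is meromorphic in $\operatorname{Re}z>0$. Its poles are simple and occur only where $d_{ab}-z\in\{2,4,\dots\}$. The zeros of the sine lie in a fixed finite union of cosets of $\mathbb Z$. Away from those points, Stirling's formula bounds the fraction by a power of $2+\mu_a+\mu_b+|z|$ on closed substrips.

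Summing over modes, $\langle\hat q(z)\phi,\psi\rangle$ continues meromorphically to $\operatorname{Re}z<m+\delta$ whenever $\phi,\psi$ are smooth and orthogonal to the finitely many low modes. Away from the possible poles it is bounded by $C\langle z\rangle^C\|\phi\|_{H^C}\|\psi\|_{H^C}$.

Locality removes the orthogonality condition. Let $\phi,\psi$ be supported in a small cap $O$, and choose caps $O_1,O_2$ so that all three are disjoint. The low modes are linearly independent on every cap. So we can correct $\phi$ in $O_1$ and $\psi$ in $O_2$ to make them orthogonal to the low modes. This does not change $\langle\hat q(z)\phi,\psi\rangle$.

Take for $\phi$ cutoffs of coordinate polynomials of degree at most two, and for $\psi$ cutoffs of exponentials $e^{i\omega\cdot\xi}$. The localized Fourier transforms of the coefficients of $\hat q(z)$ then continue with polynomial bounds in $(z,\xi)$. They decrease rapidly on $\operatorname{Re}z=m/2$. After multiplication by a polynomial that removes the poles, the three-lines theorem shows that they decrease rapidly on closed substrips of $m/2\le\operatorname{Re}z<m+\delta$.

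Thus $\hat q$ continues as a differential operator with smooth coefficients. If it has no poles, Mellin inversion on $\operatorname{Re}z=m+\delta/2$ completes the induction.

Suppose instead that $q_*\ne0$ is its residue at a point $z_*\in[m,m+\delta)$. By (15), for usable pairs,
$$\langle q_*\phi_a,\phi_b\rangle=0\quad\text{unless}\quad|\mu_a-\mu_b|-z_*\in\{2,4,\dots\}.\tag{16}$$
Let $d\le2$ be the order of $q_*$. The second-order coefficients of $\hat q$ are holomorphic for $\operatorname{Re}z<1+\epsilon$. So $d\le z_*$ whenever $z_*$ is an integer.

**Step 3: no poles when $n=2$.** For each integer $j$, the function $Q_j(l)=\langle q_*\phi_l,\phi_{l+j}\rangle$ is a polynomial in $l$ of degree at most $d$. Choose $j$ with $Q_j\not\equiv0$. Taking $l$ large in (16) gives $|j|-z_*\in\{2,4,\dots\}$, so $z_*$ is an integer.

Now take $l$ such that $\alpha$ lies strictly between $l$ and $l+j$. These pairs are usable, because $\mu_l+\mu_{l+j}=|j|\ge m+2$. They satisfy $|\mu_l-\mu_{l+j}|=|2l+j-2\alpha|$.

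* If $\alpha\notin\mathbb Z$, this number is never congruent to $z_*$ modulo $2$. So $Q_j$ has at least $|j|\ge3$ zeros.
* If $\alpha\in\mathbb Z$, then $2l+j-2\alpha$ takes each of the values $-z_*,-z_*+2,\dots,z_*$. So $Q_j$ has at least $z_*+1>d$ zeros.

Both cases are contradictory.

**Step 4: no poles when $n\ge3$.** The family $e^{it\nu}q_*e^{-it\nu}$ is $2\pi$-periodic. By (16), its $j$th Fourier coefficient is smoothing unless $|j|-z_*\in\{2,4,\dots\}$. By Egorov's theorem, the principal symbol $p\not\equiv0$ of $q_*$ has only those frequencies along each great circle.

Hence $z_*$ is an integer and $p(-x,-\xi)=(-1)^{z_*}p(x,\xi)$. Moreover $Qp$ integrates to zero along each great circle, for every homogeneous polynomial $Q(x)$ of degree $z_*$.

Restrict to any great two-sphere, regarded as the unit sphere in $\mathbb R^3$. For $\vartheta\in\mathbb R^3$ write
$$p(x,\vartheta\times x)=\sum_{|\iota|=d}a_\iota(x)\vartheta^\iota.$$
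Extend each $a_\iota$ homogeneously of degree $-2-z_*$. Then $Qa_\iota$ is even and homogeneous of degree $-2$. Its Fourier transform at $\vartheta$ is therefore $\pi|\vartheta|^{-1}$ times its integral over the great circle $x\perp\vartheta$. The vanishing integrals thus say that
$$\sum_{|\iota|=d}\partial^\iota(Qa_\iota)=0.$$
Take $Q(x)=(x\cdot x_0)^{z_*-d}(x\cdot e)^d$, with $|x_0|=1$ and $e\perp x_0$. Evaluating at $x_0$ gives $d!\,p(x_0,e\times x_0)=0$. So $p\equiv0$, a contradiction. ∎

## 7. Proof of Theorem 1

Let $U=\mathcal F_2^*\mathcal F_1$. It maps $\mathcal N_1^\perp$ unitarily onto $\mathcal N_2^\perp$, vanishes on $\mathcal N_1$, and satisfies $H_2U=UH_1$. Fix $R_0$ as in Theorem 3 for both operators. Fix $c\ge1$ with $H_j+c\ge1$.

**Step 1: $U$ is the identity to infinite order.** We claim that for $f\in\mathcal N_1^\perp\cap D(H_1^{n+1})$, large $T$ and every $N$,
$$|Uf-f|_T\le C_NT^{-N}\|(H_1+c)^{n+1}f\|.\tag{17}$$

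The operator $(H_j+c)^{-n}$ maps $L^2$ to $L^\infty$, so $r^{-n}(H_j+c)^{-n}\mathcal F_j^*$ is Hilbert–Schmidt. Thus
$$\int_0^\infty(k^2+c)^{-2n}\|r^{-n}E_j(k)\|^2_{\mathfrak h\to L^2}\,dk<\infty.\tag{18}$$
On the end, $w(k)=(E_2(k)-E_1(k))\mathcal F_1f(k)$ satisfies $w(k)\simeq0$ and
$$(H_2-k^2)w(k)=-r^{-2}(B_2-B_1)E_1(k)\mathcal F_1f(k).$$
Apply Lemma 6 to a cutoff of $w(k)$, and let $\Lambda\to\infty$. By Proposition 11 and elliptic estimates,
$$|w(k)|_T\le C_NT^{-N}(k^2+c)\sum_j\|r^{-n}E_j(k)\|\,\|\mathcal F_1f(k)\|$$
uniformly in $k>0$. Since $Uf-f=(2\pi)^{-1/2}\int w(k)\,dk$ on the end, (17) follows from (18) and Cauchy–Schwarz.

**Step 2: $U$ does not enlarge supports.** Let $R\ge R_0$, and let $f\in C_c^\infty(\{r<R\}\setminus\partial M_1)$ be orthogonal to $\mathcal N_1$. Put
$$u_1(t)=\cos(t\sqrt{H_1})f,\qquad u_2(t)=Uu_1(t).$$
Then $u_2$ solves the wave equation for $H_2$. All Sobolev norms of $u_1,u_2$ and of their time derivatives are bounded in $t$. By (17) and interpolation, $u_2-u_1$ decreases rapidly in $r$ with all derivatives, uniformly in $t$.

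By finite propagation speed, $u_1=0$ for $r>|t|+R$. So Theorem 3 applies to $u_2$, and
$$Uf=0\quad\text{for }r>R.\tag{19}$$
The same statement holds for $U^*$, with the indices exchanged.

**Step 3: the operators agree on the end.** We argue as in the Gelfand–Levitan–Marchenko method. Let $\varphi_1,\dots,\varphi_p$ be a basis of eigenfunctions of $\mathcal N_1$. They are linearly independent on $\{r<R_0\}$, by elliptic unique continuation. Choose $f_i\in C_c^\infty(\{r<R_0\}\setminus\partial M_1)$ with $\langle f_i,\varphi_j\rangle=\delta_{ij}$. The functions $\eta_i=Uf_i$ are smooth and lie in $L^2$.

By (19) and density, every $f\in L^2$ supported in $r\le R$ satisfies
$$Uf=\sum_i\langle f,\varphi_i\rangle\eta_i\quad\text{for }r>R.$$
So for $r>r'>R_0$ the operator-valued kernel of $U$ is
$$K_+(r,r')=\sum_i\eta_i(r)\langle\,\cdot\,,\varphi_i(r')\rangle_{\mathfrak h}.$$
The same argument for $U^*$ gives a kernel $K_-$ of the same form for $r'>r>R_0$.

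Let $K$ be the Hilbert–Schmidt operator on $L^2((R_0,\infty);\mathfrak h)$ with kernel $K_\pm$ on the two sides of the diagonal. The compression of $U$ to this space, minus $K$, commutes with every projection $1_{\{r<R\}}$. It is therefore multiplication by a bounded measurable operator function $D(r)$.

Put $J(r)=K_+(r,r)-K_-(r,r)$. Test $H_2U=UH_1$ against fixed smooth functions on $\mathbb S$, and compare distribution kernels in $(r,r')$. The jump of $K$ contributes $-2J'(r)\delta(r-r')$, where now $J'=dJ/dr$. All its other contributions are locally bounded functions. These vanish off the diagonal, and hence almost everywhere. What remains is
$$-2D'\partial_r-D''+r^{-2}(B_2D-DB_1)-2J'=0.$$
Thus $D$ is constant.

To find the constant, fix $f\in C_c^\infty((R_0,\infty)\times\mathbb S)$ and let $f_L(r)=f(r-L)$. As $L\to\infty$, these translates tend weakly to zero and stay bounded in $D(H_1^{n+1})$. So $Kf_L\to0$, and the projections of $f_L$ on $\mathcal N_1$ tend to zero. Now (17) gives $(D-1)f_L\to0$, so $D=1$.

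Consequently $B_2(r)-B_1(r)=2r^2J'(r)$ has finite rank. It is also a differential operator on a sphere of positive dimension, so it is zero. Comparing the terms of order two, one and zero shows that $g$, $A$ and $V$ agree for $r>R_0$, in the coordinates and gauge of Section 2.

**Step 4: the interior.** Corollary 7 and elliptic unique continuation now give $E_1(k)\phi=E_2(k)\phi$ for $r>R_0$. So for $f,h\in C_c^\infty(\{r>R_0\})$, the spectral measures of $H_1$ and $H_2$ associated with $(f,h)$ have the same absolutely continuous part.

They also have the same moments, since $\langle H_1^jf,h\rangle=\langle H_2^jf,h\rangle$ by locality. Their point parts are finitely supported by Lemma 8, so these agree as well. By Duhamel's formula, a source supported in $r>R_0$ produces the same wave in $r>R_0$ on both manifolds.

Fix $R_1>R_0$. Let $X_j=\{r\le R_1\}\subset M_j$ and $\Sigma=\{r=R_1\}$. Let $y_1$ solve the wave equation on $X_1$ with zero initial data, Dirichlet data in $C_c^\infty((0,\infty)\times\Sigma)$, and zero data on $\partial M_1$. Extend $y_1$ smoothly to $M_1$ so that it vanishes for $r>R_1+1$ and for small $t$.

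The source $(\partial_t^2+H_1)y_1$ is supported in $r\ge R_1$. The wave it produces on $M_2$ equals $y_1$ near $\Sigma$ and solves the homogeneous equation on $X_2$. So the two Dirichlet-to-Neumann maps on $\Sigma$ agree.

By (BC) there are an isometry $X_1\to X_2$ and a gauge transformation that match $A$ and $V$ and are the identity on $\Sigma$. The isometry preserves normal geodesics, so near $\Sigma$ it is the identity in the coordinates $(r,\omega)$. The gauge transformation is constant in $r$ there, because neither magnetic potential has a radial component.

Both therefore extend smoothly by the identity over the end. Undoing the normalizations of Section 2 gives $\Phi$ and $\kappa$. ∎
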